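\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EP}{\mathcal{EP}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Single equations in nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm for single equations in every free two-step nilpotent group, and in every two-step nilpotent group whose commutator subgroup has rank at most three. We then prove that there is no such algorithm in any non-abelian free nilpotent group of step at least three, with the possible exception of the group of step three and rank two. Along the way we show that Hilbert's Tenth Problem is undecidable for systems of three quadratic equations.
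\end{abstract}
\maketitle

\section{Introduction}

\subsection{The equation problems}

An equation over a group $G$ has the form $w=1$, where $w$ is a word in variables and elements of $G$. Following Duchin, Liang and Shapiro \cite{dls}, we write $\EP_1$ for the problem of deciding whether one equation has a solution in $G$, and $\EP$ for the same problem for finite systems. All nilpotent groups in this paper are finitely generated, and $N(p,q)$ is the free nilpotent group of step $p\ge2$ and rank $q\ge2$.

The main theorem of \cite{dls} is that $\EP_1$ is decidable in two-step groups whose commutator subgroup has rank one. Its proof produces one quadratic equation over $\Z$. A commutator subgroup of rank $d$ produces $d$ of them, and a remark in \cite{dls} raises the possibility that these systems are special enough to be decided. The other relevant results known to us are listed below; see \cite{survey} for more history.

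\medskip
{\bf Single equations}
\begin{itemize}
\item Equations in one variable are decidable in all two-step groups (Repin \cite{repin}), and equations in two variables are decidable in $N(2,2)$ (Truss \cite{truss}).
\item The rank-one theorem holds for finite extensions as well (Levine \cite{levine}).
\item There is a two-step group in which the equations $[x,y]=g$ are undecidable (Roman'kov \cite{romankov}).
\item $\EP_1$ is undecidable in free nilpotent groups of step at least five, and in those of step at least three and sufficiently large rank (work of Roman'kov, Repin, Burke and Truss; see \cite{burke,survey,truss}).
\end{itemize}

{\bf Systems of equations}
\begin{itemize}
\item $\EP$ is undecidable in every $N(p,q)$ \cite{dls}.
\item More generally, it is undecidable in every nilpotent group that is not virtually abelian. This follows from \cite{gmo} and the solution of Hilbert's Tenth Problem for rings of integers \cite{abhs,kp}.
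\end{itemize}

We show that $\EP_1$ is decidable in every two-step group with commutator subgroup of rank at most three, and in every $N(2,q)$ (Theorem~\ref{decidable}). We also show that it is undecidable in $N(p,q)$ whenever $p\ge3$ and $(p,q)\ne(3,2)$ (Theorem~\ref{undecidable}). The status of $\EP_1$ in free nilpotent groups is therefore as follows.
\[
\begin{array}{c|cc}
 & q=2 & q\ge3\\ \hline
p=2 & \text{decidable} & \text{decidable}\\
p=3 & \text{open} & \text{undecidable}\\
p\ge4 & \text{undecidable} & \text{undecidable}
\end{array}
\]
As far as we know, the new cases are commutator ranks two and three, the groups $N(2,q)$ with $q\ge3$, and the groups $N(3,q)$ and $N(4,q)$ of small rank. In addition, $\EP_1$ is undecidable in a finite extension of $N(2,3)$ (Corollary~\ref{virtual}), so Levine's theorem has no analogue in rank three. We have not been able to settle $N(3,2)$. The final remark describes an obstacle to finding an algorithm there.

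\subsection{Relationship to number theory and logic}\label{facts}

We rely on three classical results.
\begin{enumerate}
\item[(A)] There is an algorithm deciding whether a quadratic polynomial over $\Z$ has an integer zero \cite{siegel}. By parametrizing cosets of lattices, one may add any number of linear equations and congruences, as in \cite{dls}.
\item[(B)] There is an algorithm which, given a prime $\ell$ and a finite system of polynomial equations and inequations over $\Z$, decides whether the system has a solution in the ring $\Z_\ell$ of $\ell$-adic integers \cite{ak,cohen}.
\item[(C)] There is no algorithm which, given integer quadratic forms $Q_0,\dots,Q_r$ in $x_0,\dots,x_n$, decides whether they have a common integer zero with $x_0=1$. This is the negative solution of Hilbert's Tenth Problem \cite{mat}, combined with Skolem's reduction to degree two.
\end{enumerate}
A family of forms as in (C) will be called a \emph{quadratic system}. It is \emph{solvable} if it has such a zero.

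The systems that come from a two-step group turn out to be bilinear and alternating, and we decide them by local-global arguments. The tools are familiar in number theory: strong approximation for the symplectic group, and strong approximation for affine space with a subset of codimension two removed (see \cite{cx}). We prove the forms that we need.

For undecidability we encode polynomials by iterated commutators, as in \cite{dls,truss}. A fixed group supplies only a fixed number of polynomial equations, so the task is to compress a quadratic system into very few of them. Positivity lets a few equations enforce many multiplications by one unknown $\lambda$, and the standard device of reading digits in base $\lambda$ then recovers the system. In particular, three quadratic equations are already undecidable, as are one quadratic and one cubic equation (Proposition~\ref{few}). We have not found these two statements in the literature.

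\subsection{Nilpotent groups}

Our conventions are $[g,h]=g^{-1}h^{-1}gh$ and $[g_1,\dots,g_k]=[[g_1,\dots,g_{k-1}],g_k]$. The lower central series is $G_1=G$, $G_{i+1}=[G_i,G]$. The rank of an abelian group means its torsion-free rank.

In a $p$-step group, a $p$-fold commutator depends only on the images of its arguments in $G/G_2$, and it is linear in each of them. For $G=N(p,q)$, the group $G_p$ is the degree $p$ part of the free Lie ring on $q$ generators. It is thus free abelian, and graded by the degree in each generator.

If $q'\le q$, then $N(p,q')$ is a retract of $N(p,q)$. An equation over the smaller group is therefore solvable in one of these groups exactly when it is solvable in the other. So undecidability passes from $N(p,q')$ to $N(p,q)$.

\section{Two-step groups}

By a \emph{lattice coset} in a rational vector space we mean a translate of a lattice of full rank. Its image in a quotient space is a lattice coset, and its intersection with a subspace is empty or a lattice coset; both can be computed. After multiplication by a common denominator, a lattice coset in $\Q^n$ becomes a finite union of residue classes in $\Z^n$ to some modulus.

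Let $G$ be a two-step group, and let $L$ be the free abelian group on a finite generating set. Then $L$ maps onto $G/G_2$, and the commutator induces an alternating bilinear map $\omega\colon L\times L\to G_2$.

\begin{lemma}\label{reduction}
Given an equation over $G$, one can either decide it or compute the following data:
\begin{itemize}
\item elements $e_j\in L$, which determine $W=\bigl(G_2/\sum_j\omega(L,e_j)\bigr)\otimes\Q$ and an induced alternating map $\bar\omega\colon (L\otimes\Q)^2\to W$;
\item an element $c\in W$, an integer $k$, and finitely many lattice cosets in $(L\otimes\Q)^{2k}$.
\end{itemize}
The equation is solvable if and only if one of the cosets contains a solution of
\begin{equation}\label{reduced}
\sum_{i=1}^k\bar\omega(x_i,y_i)=c.
\end{equation}
\end{lemma}

\begin{proof}
After an automorphism of the free group on the variables, only $x_1$ can have nonzero exponent sum. Since commutators are central, the equation can be collected into the form
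\[
x_1^m\,g\,\prod_{i<j}[x_i,x_j]^{\gamma_{ij}}\prod_i[x_i,g_i]=1
\]
with constants $g,g_i$.

Suppose that $m\neq0$. There are finitely many possible images of $x_1$ in $G/G_2$. For each of them choose a lift $h$, and write $x_1=hz$ with $z\in G_2$. A suitable $z$ exists exactly when the left side, evaluated at $x_1=h$, is an $m$th power in $G_2$. This depends only on the classes of the other variables in $L/mL$, so it is a finite check.

Suppose that $m=0$. There is no solution unless $g\in G_2$, and in that case we may regard the variables as elements of $L$. Put the alternating matrix $(\gamma_{ij})$ in normal form by a unimodular change of variables. After renaming, and in additive notation, the equation is
\[
\sum_{i=1}^k\bigl(\delta_i\omega(x_i,y_i)+\omega(x_i,g_i)+\omega(h_i,y_i)\bigr)+\sum_j\omega(z_j,e_j)+g=0,
\]
with nonzero integers $\delta_i$. We eliminate the variables $z_j$ by passing to $G_2/\sum_j\omega(L,e_j)$. Split this group as the sum of a free abelian group and a finite group $T$. The $T$-component of the equation selects certain residue classes of the variables modulo $|T|$. The other component is an equation in $W$, where the $i$th summand equals
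\[
\bar\omega(\delta_ix_i+h_i,\;y_i+g_i/\delta_i)-\bar\omega(h_i,g_i)/\delta_i .
\]
Taking $\delta_ix_i+h_i$ and $y_i+g_i/\delta_i$ as new variables gives \eqref{reduced}.
\end{proof}

The next lemma deals with free two-step groups. Let $\langle\, ,\rangle$ be the standard symplectic form on $\Q^{2k}$.

\begin{lemma}\label{symplectic}
Let $C$ be an alternating $m\times m$ integer matrix, and fix a residue class in $(\Z^{2k})^m$ modulo $M$. If the system $\langle v_i,v_j\rangle=C_{ij}$ has a solution in this class over every $\Z_\ell$, then it has one over $\Z$. The existence of such a solution is decidable.
\end{lemma}

\begin{proof}
After a change of basis in $\Z^m$, we have $C=C'\oplus0$ with $C'$ nonsingular of size $2h$. Local solvability gives $h\le k$. Choose $w_1,\dots,w_{2h}\in\Q^{2k}$ with Gram matrix $C'$, and a maximal isotropic subspace $U$ of their orthogonal complement. Let $S$ be a nonempty finite set of primes containing those that divide $M$ or a denominator of some $w_i$, and put $R=\Z[1/\ell:\ell\in S]$.

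In a solution over $\Z_\ell$, the last $m-2h$ vectors span an isotropic subspace orthogonal to the first $2h$. By Witt's theorem, the solution has the form
\begin{equation}\label{witt}
(gw_1,\dots,gw_{2h},\,gu_{2h+1},\dots,gu_m),\qquad g\in \mathrm{Sp}_{2k}(\Q_\ell),\quad u_i\in U\otimes\Q_\ell .
\end{equation}
Write $g$ as a product of transvections $v\mapsto v+\tau\langle v,e\rangle e$, using the same number of factors for each $\ell\in S$. Write the $u_i$ in a basis of $U\cap\Z^{2k}$. Then \eqref{witt} is a polynomial function, with coefficients in $R$, of the parameters $\tau,e$ and the coordinates of the $u_i$. Every choice of these parameters gives a solution of the system.

Since $R$ is dense in $\prod_{\ell\in S}\Q_\ell$, there is a solution over $R$ as close as we like to the given local solutions for $\ell\in S$. It is then integral and lies in the given class.

To decide the system, search simultaneously for an integer solution in the class and for a multiple of $M$ modulo which the class contains no solution. By compactness of $\Z_\ell$, one of the searches ends.
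\end{proof}

For commutator subgroups of small rank, we will choose $x$ first and then solve linear equations for $y$. Let $A(x)$ be a $d\times n$ matrix of integer linear forms in $n$ variables. Call $x$ \emph{regular} if $A(x)$ has rank $d$.

\begin{lemma}\label{fibration}
Suppose that the non-regular points have codimension at least two in $\C^n$. Fix $c\in\Z^d$ and a residue class of $(x,y)\in\Z^n\times\Z^n$ modulo $M$. One can compute a finite set $S$ of primes with the following property. If $A(x)y=c$ has a solution in the class over $\Z_\ell$, with $x$ regular, for each $\ell\in S$, then it has an integer solution in the class.
\end{lemma}

\begin{proof}
Let $f_i$ be the $d\times d$ minors of $A$, and choose a regular $x^*\in\Z^n$. Let $S$ consist of the primes dividing $M\gcd_i f_i(x^*)$.

For $\ell\in S$, Cramer's rule shows that every $x$ close enough to that of the given local solution also extends to a solution in the class over $\Z_\ell$. So there is a residue class $\mathcal C\subset\Z^n$, whose modulus $M'$ has all its prime factors in $S$, such that every $x\in\mathcal C$ lies in the prescribed class modulo $M$ and extends in this way for all $\ell\in S$.

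The lines joining $x^*$ to non-regular points lie in a proper subvariety of $\C^n$. As $\mathcal C$ is Zariski dense, there is a point $x'\ne x^*$ in $\mathcal C$ such that all complex points on the line $x(\tau)=x'+\tau(x^*-x')$ are regular. The polynomials $f_i(x(\tau))$ have no common root, so the ideal that they generate in $\Z[\tau]$ contains an integer $B\neq0$.

Choose an integer $\tau$ that is $0$ modulo $M'$, and $1$ modulo each prime outside $S$ that divides $B$. Then $x=x(\tau)$ lies in $\mathcal C$, and $A(x)$ has rank $d$ modulo every prime outside $S$. If $y^0$ represents the prescribed class of $y$, the linear system $A(x)(y^0+My')=c$ can be solved for $y'$ over every $\Z_\ell$. It can therefore be solved over $\Z$.
\end{proof}

\begin{lemma}\label{three}
There is an algorithm which, given alternating forms $\omega_1,\dots,\omega_d$ on $\Q^n$ with $d\le3$, a vector $c\in\Q^d$, and a lattice coset in $\Q^n\times\Q^n$, decides whether the coset contains a solution of $\omega_i(x,y)=c_i$ for $1\le i\le d$.
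\end{lemma}

\begin{proof}
We use induction on $d$. Fact (A) covers $d\le1$, so let $d$ be $2$ or $3$. We may assume that the forms are linearly independent. After passing to a quotient of $\Q^n$, we may also assume that their common radical is zero. After scaling, the forms and $c$ are integral, and we are looking for $(x,y)\in\Z^n\times\Z^n$ in one residue class modulo $M$.

Write $\omega=(\omega_1,\dots,\omega_d)$ and $\omega_t=\sum t_i\omega_i$. Let $\Delta\subset\PP^{d-1}(\C)$ be the set of $t$ for which $\omega_t$ has rank two. It is defined by the quadratic equations $\omega_t\wedge\omega_t=0$. Off $\Delta$, the rank is at least four.

\smallskip
\emph{Case 1: $n\le4$.}
Every integer pair can be written as $(x,y)=(e,f)g$, where $e,f$ are part of a basis of $\Z^n$ and $g$ is a $2\times2$ integer matrix. Then $\omega(x,y)=\det(g)\,\omega(e\wedge f)$. Run through the residues $(e^0,f^0,g^0)$ modulo $M$ for which $e^0,f^0$ are part of a basis of $(\Z/M)^n$ and $(e^0,f^0)g^0$ is the given class.

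Suppose that $\pi\in\Lambda^2\Z^n$ satisfies $\pi\wedge\pi=0$ and $\pi\equiv e^0\wedge f^0$. Write $\pi=e\wedge f$ with integer vectors $e,f$. Modulo $M$, the pair $(e,f)$ differs from $(e^0,f^0)$ by an element of $\mathrm{SL}_2(\Z/M)$. This element lifts to $\mathrm{SL}_2(\Z)$, so we can arrange that $(e,f)\equiv(e^0,f^0)$. It therefore suffices to decide the system
\[
\det(g)\,\omega(\pi)=c,\qquad \pi\wedge\pi=0,\qquad g\equiv g^0,\qquad \pi\equiv e^0\wedge f^0 .
\]
If $c\neq0$, there are finitely many possible values of $\det g$. If $c=0$, then $\det g=0$ or $\omega(\pi)=0$. Each alternative gives separate problems for $g$ and for $\pi$. Since $n\le4$, each of these problems has at most one quadratic equation, and (A) decides it.

\smallskip
\emph{Case 2: $n\ge5$ and $\Delta$ is infinite.}
The \emph{support} of an exterior form is the smallest space of linear forms in terms of which it can be written. The supports of any basis of $\langle\omega_1,\dots,\omega_d\rangle$ together span a space of dimension $n$. The line through two points of $\Delta$ lies in $\Delta$ exactly when their supports have a nonzero intersection. Thus $d=2$ would give $n=3$. So $d=3$, and $\Delta$ contains a line or a smooth conic.

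If $\Delta$ contained two lines, their common point and one further point on each would give $n\le4$. In particular, $\Delta\neq\PP^2$. If $\Delta$ contained a smooth conic $F=0$, then $\omega_t\wedge\omega_t=F(t)\Omega$ for a fixed $\Omega\ne0$. For distinct points $t,t'$ of the conic, $\omega_t\wedge\omega_{t'}$ would be a nonzero multiple of $\Omega$. So all these $\omega_t$ would be supported in the four-dimensional support of $\Omega$, and again $n\le4$.

Hence $\Delta$ contains exactly one line, which is consequently defined over $\Q$. After changing the basis of forms, $\omega_1=\xi_0\wedge\xi_1$ and $\omega_2=\xi_0\wedge\xi_2$ for integer linear forms $\xi_i$.

The group $\mathrm{SL}_2(\Z)$ acts on pairs $(x,y)$, preserving $\omega(x,y)$ and permuting the residue classes. Every orbit contains a pair with $\xi_0(y)=0$. So it suffices to look for solutions with $\xi_0(y)=0$ in the finitely many translates of the given class. The first two equations become
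\[
\xi_0(x)\xi_1(y)=c_1,\qquad \xi_0(x)\xi_2(y)=c_2 .
\]
If $(c_1,c_2)\neq0$, there are finitely many possible values of $\xi_0(x)$. Otherwise $\xi_0(x)=0$ or $\xi_1(y)=\xi_2(y)=0$. Each alternative is linear. Only the third equation remains quadratic, so (A) applies.

\smallskip
\emph{Case 3: $n\ge5$ and $\Delta$ is finite.}
Let $A(x)$ be the matrix of $y\mapsto\omega(x,y)$. The non-regular points form the union of the kernels of the $\omega_t$. Finitely many of these kernels have codimension two. The rest have codimension at least four and vary in a family of dimension at most two. Thus Lemma~\ref{fibration} applies.

For each rational $t\in\Delta$, we can decide by induction whether there is a solution with $x,y\in\ker\omega_t$. Suppose that there is none. We claim that every integer solution in the class is then, for each prime $\ell$, an $\ell$-adic limit of solutions with $x$ regular. Given the claim, the local conditions of Lemma~\ref{fibration} are necessary as well as sufficient, and (B) decides them.

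First we check that the complex solutions with $x$ non-regular form a variety of dimension less than $2n-d$.
\begin{itemize}
\item The points $x$ where $A(x)$ has rank $d-1$ contribute dimension at most $(n-2)+(n-d+1)$.
\item Suppose that $d=3$ and $A(x)$ has rank one. The $t$ with $x\in\ker\omega_t$ form a line, which meets a fixed line disjoint from $\Delta$. Such $x$ have codimension at least three, and contribute dimension at most $(n-3)+(n-1)$.
\item Rank zero occurs only at $x=0$, which contributes dimension at most $n$.
\end{itemize}
Call a solution \emph{smooth} if the differential of $\omega$ has rank $d$ there. Near a smooth solution, the $\Q_\ell$-solutions form a manifold of dimension $2n-d$, so they include solutions with $x$ regular. It is thus enough to approximate by smooth solutions.

Let $(x,y)$ be an integer solution in the class. If $x=y=0$, replace $x$ by a small regular vector. Otherwise, change the basis of forms so that $\omega_1,\dots,\omega_e$ span the space of those $\omega_t$ whose kernel contains both $x$ and $y$. Then $e<d$, and the solution is smooth if $e=0$. For $\epsilon\ne0$, the pair $(x+\epsilon u,y+\epsilon v)$ is a solution exactly when
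\begin{equation}\label{perturb}
\begin{aligned}
\omega_i(u,v)&=0 &&(i\le e),\\
\omega_i(u,y)+\omega_i(x,v)+\epsilon\,\omega_i(u,v)&=0 &&(i>e).
\end{aligned}
\end{equation}
By the implicit function theorem over $\Q_\ell$, it suffices to find a rational solution of \eqref{perturb} with $\epsilon=0$ at which the Jacobian in $(u,v)$ has rank $d$.

Suppose that $e=1$. By our assumption, $\omega_1$ has rank at least four, so it is nondegenerate on some four-dimensional subspace $V\subset\Q^n$. The quadratic form $\omega_1(u,v)$ is nondegenerate on $V\times V$, and it vanishes on $V\times0$ and on $0\times V$. The $d-1$ linear equations in \eqref{perturb} are independent, and they cut out a subspace $H$ of codimension at most two in $V\times V$. The radical of the quadratic form on $H$ has dimension at most two. But $H$ meets each of $V\times 0$ and $0\times V$ in dimension at least two. So $H$ contains an isotropic vector outside this radical, and that vector is the required solution.

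Suppose that $e=2$, so $d=3$. By the symmetry $(x,y)\mapsto(y,-x)$, we may assume that $x\ne0$. Then $\xi=\omega_3(x,\cdot)$ is nonzero. For each $\omega_t$ in the pencil spanned by $\omega_1$ and $\omega_2$, the condition $\omega_t(u,\cdot)\in\C\xi$ defines a proper subspace of vectors $u$. This subspace has codimension at least three for all but finitely many $t$. Hence there is a rational $u$ for which $\omega_1(u,\cdot)$, $\omega_2(u,\cdot)$ and $\xi$ are independent. For this $u$ and $\epsilon=0$, the system \eqref{perturb} is linear in $v$ and of rank three. This proves the claim.
\end{proof}

\begin{theorem}\label{decidable}
$\EP_1$ is decidable in every two-step nilpotent group whose commutator subgroup has rank at most three, and in $N(2,q)$ for every $q$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{reduction}. The left side of \eqref{reduced} is an alternating function of the two vectors $(x_1,\dots,x_k)$ and $(y_1,\dots,y_k)$. If $G_2$ has rank at most three, then $\dim W\le3$, and Lemma~\ref{three} applies.

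For $G=N(2,q)$, take $L=\Z^q$, so that $G_2=\Lambda^2L$. If $E$ is the rational span of the $e_j$, then $W=\Lambda^2(\Q^q/E)$. Identify $\Q^q/E$ with $\Q^m$, project the cosets to $(\Q^m)^{2k}$, and clear denominators. We must solve $\sum x_i\wedge y_i=c$ in finitely many residue classes. Form the matrix with rows $x_1,y_1,\dots,x_k,y_k$, and call its columns $v_1,\dots,v_m$. The coordinates of $\sum x_i\wedge y_i$ are the numbers $\langle v_i,v_j\rangle$, so Lemma~\ref{symplectic} applies.
\end{proof}

\section{Higher-step groups}

We first compress a quadratic system into one quadratic equation together with many multiplications by a single integer $\lambda$.

\begin{lemma}\label{compress}
From a quadratic system one can compute a positive integer $D$ divisible by $3$, and pairs $(P_j,P_j')$, $0\le j\le J$, of integer linear forms in variables $X=(X_0,X_1,\dots)$, with the properties below. Put $\Psi=\sum_{j\ge1}P_j^2-P_0^2$, and call an integer vector $X$ \emph{$\lambda$-geometric} if $P_j'(X)=\lambda P_j(X)$ for all $j\ge1$.
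\begin{enumerate}
\item[(i)] $(P_1,P_1')=(X_0,X_1)$, and $(P_0,P_0')=\sum_{j\ge1}n_j(P_j,P_j')$ for some integers $n_j$.
\item[(ii)] There is an integer polynomial $h$ with $h(0)=1$ such that $P_0(X)=h(\lambda)X_0$ for every $\lambda$-geometric $X$.
\item[(iii)] If the system is solvable, then for every sufficiently large multiple $\lambda$ of $D$ there is a $\lambda$-geometric $X$ with $X_0=1$ and $\Psi(X)=0$.
\item[(iv)] Let $\lambda$ be an integer with $|\lambda|\ge D$, and put $\mu=1+1/\lambda$. If there are $\lambda$-geometric $X,Y$ with $X_0=1$, $Y_0=0$ and $\Psi(X)+\mu\Psi(Y)=0$, then the system is solvable.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the system be $Q_0,\dots,Q_r$. We may assume that four of its variables $x_0,\dots,x_n$, other than $x_0$, occur in no $Q_i$. Choose an integer $\kappa\ge1$ that bounds the sum of the absolute values of the coefficients of each $Q_i$. Then $|Q_i(x)|\le\kappa|x|^2$, where $|x|^2=\sum x_k^2$. Put
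\[
D=24\kappa,\qquad m=r+1,\qquad g=(1+\lambda^2)^m,\qquad g^2=\sum_{i=0}^{2m}f_i\lambda^{2i}.
\]
All the $f_i$ are positive. Set $Q_i=0$ for $i>r$. Using $\pm2x_kx_l=(x_k\pm x_l)^2-x_k^2-x_l^2$, write each form
\[
Df_i|x|^2+2Q_i(x)\qquad(0\le i\le 2m)
\]
as a sum of squares of integer linear forms. Since $D>2\kappa$, we can do this so that every $x_k$ is one of these linear forms.

Multiply the linear forms in the $i$th sum by $\lambda^i$. Let $L_1,\dots,L_J$ list all the resulting forms, with repetitions, together with $(\lambda-1)gx_0$. Take $L_1=x_0$, and put $L_0=(\lambda+1)gx_0$. Then
\begin{equation}\label{identity}
\sum_{j\ge1}L_j^2-L_0^2=g^2\bigl(D|x|^2-4\lambda x_0^2\bigr)+2\sum_{i=0}^r\lambda^{2i}Q_i(x).
\end{equation}

Introduce variables $X_{k,i}$ for $0\le k\le n$ and $0\le i\le2m+2$, with $X_0=X_{0,0}$ and $X_1=X_{0,1}$. Obtain $P_j$ from $L_j$ by replacing each monomial $\lambda^ix_k$ with $X_{k,i}$, and obtain $P_j'$ by replacing it with $X_{k,i+1}$. The list contains $\lambda^ix_k$ for all $k$ and all $i\le2m$. Since $L_0=(\lambda-1)gx_0+2gx_0$, this gives (i).

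It also shows that a $\lambda$-geometric $X$ satisfies $X_{k,i}=\lambda^ix_k$ for $i\le2m+1$, where $x_k=X_{k,0}$. So $P_j(X)=L_j(x)$ for all $j$, and $\Psi(X)$ is given by \eqref{identity}. This proves (ii), with $h=(\lambda+1)g$. Conversely, every integer vector $x$ gives a $\lambda$-geometric vector $X_{k,i}=\lambda^ix_k$.

For (iii), take a solution $x$ of the system. By Lagrange's theorem, we can adjust the four spare variables so that $|x|^2=4\lambda/D$. Then \eqref{identity} vanishes.

For (iv), let $x,y$ correspond to $X,Y$, and put $\rho=|x|^2+\mu|y|^2$. Then
\begin{equation}\label{digits}
g^2(D\rho-4\lambda)=-2\sum_{i=0}^r\lambda^{2i}\bigl(Q_i(x)+\mu Q_i(y)\bigr).
\end{equation}
As $g^2\ge\lambda^4\sum_{i\le r}\lambda^{2i}$, we get $|D\rho-4\lambda|\le2\kappa\rho\lambda^{-4}\le D\rho/2$. Thus $D\rho\le8|\lambda|$, that is, $\kappa\rho\le|\lambda|/3$. It follows that $|D\rho-4\lambda|<1/|\lambda|$. But $\lambda\rho$ is an integer, so $D\rho=4\lambda$. Multiplying \eqref{digits} by $\lambda$ now gives
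\[
\sum_{i=0}^r\Bigl(\lambda^{2i}Q_i(y)+\lambda^{2i+1}\bigl(Q_i(x)+Q_i(y)\bigr)\Bigr)=0 .
\]
Since $\mu\ge1/2$, we have $|Q_i(x)|+|Q_i(y)|\le2\kappa\rho<|\lambda|$. So the coefficient of each power of $\lambda$ is an integer of absolute value less than $|\lambda|$, and all these coefficients must vanish. Hence $Q_i(x)=0$ for all $i$.
\end{proof}

\begin{proposition}\label{few}
Solvability in integers is undecidable for
\begin{enumerate}
\item[(a)] systems of three equations of degree at most two;
\item[(b)] systems of two equations, of degrees at most two and three respectively.
\end{enumerate}
\end{proposition}

\begin{proof}
Begin with a quadratic system $Q_0,\dots,Q_r$.

(a) In Lemma~\ref{compress}, substitute $X_0=1$ and $X_1=\lambda=D(2s+1)$, with $s$ a new variable. Put $w_j=(P_j,P_j')$. The identity of symmetric $2\times2$ matrices
\[
\sum_{j\ge1}w_j\otimes w_j=w_0\otimes w_0
\]
consists of three quadratic equations. If it holds, any real linear form that kills $w_0$ kills every $w_j$. So all the $w_j$ are multiples of $w_1=(1,\lambda)$, which means that $X$ is $\lambda$-geometric. For such $X$, the three equations read $\Psi=\lambda\Psi=\lambda^2\Psi=0$. By (iii), and by (iv) with $Y=0$, they are solvable exactly when the original system is.

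(b) Introduce variables $t$ and $Z_{kl}$ for $0\le k,l\le n$. Let $\widetilde Q_i(Z)$ be the linear form obtained from $Q_i$ by replacing $x_kx_l$ with $Z_{kl}$. With $x_0=1$, consider
\[
t=\sum_kx_k^2,\qquad t^2-2\sum_{k,l}Z_{kl}x_kx_l+\sum_{k,l}Z_{kl}^2+\sum_i\widetilde Q_i(Z)^2=0 .
\]
Given the first equation, the second says that $\sum(Z_{kl}-x_kx_l)^2+\sum\widetilde Q_i(Z)^2=0$. So this pair is also solvable exactly when the original system is. Both parts now follow from (C).
\end{proof}

Part (a) shows that Theorem~\ref{decidable} does not pass to finite extensions.

\begin{corollary}\label{virtual}
$\EP_1$ is undecidable in some group containing $N(2,3)$ with finite index.
\end{corollary}

\begin{proof}
Let $F$ be the group of order $48$ that permutes and inverts the generators $a,b,c$, and work in $N(2,3)\rtimes F$. Let $\sigma\in F$ fix $a$ and invert $b$ and $c$. Let $\rho\in F$ send $a,b,c$ to $b,c,a$.

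Every value of the word $x^{48}(x^{48})^\sigma$ lies in $N(2,3)$, and has the form $a^n$ modulo the commutator subgroup of $N(2,3)$. All multiples of $96$ occur as $n$. For a product $u$ of $96$ copies of this word in distinct variables, the exponents that occur therefore form a nonzero subgroup $k\Z$.

Take copies $u_1,u_2,\dots$ of $u$ in disjoint sets of variables, and put $u_0=a^k$. If $u_i$ has exponent $kn_i$, then $n_0=1$ and $[u_i,u_j^\rho]=[a,b]^{k^2n_in_j}$. Conjugating by $\rho$ and $\rho^2$ gives the same powers of $[b,c]$ and $[c,a]$. A product of powers of these words encodes any three quadratic equations in the $n_i$.
\end{proof}

We turn to free nilpotent groups. In $N(3,3)$ we use Hermitian positivity in place of the real positivity in Proposition~\ref{few}(a).

\begin{proposition}\label{N33}
$\EP_1$ is undecidable in $N(3,3)$.
\end{proposition}

\begin{proof}
Let $G=N(3,3)$ have generators $a,b,c$, and let $W=\Z b\oplus\Z c$. Write $\bar g\in W$ for the image of $g\in G$ after abelianizing and deleting $a$. Grade $G_3$ by the degree in $a$. The part of degree zero has basis $[b,c,b]$, $[b,c,c]$. The part of degree one has basis $[a,b,b]$, $[a,b,c]$, $[a,c,b]$, $[a,c,c]$, and we identify it with $W\otimes W$ by $[a,u,v]\leftrightarrow u\otimes v$.

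\smallskip
\emph{Step 1: a matrix equation.}
Apply Lemma~\ref{compress} to a quadratic system. Replace its variables by a tuple $Z=(Z_0,Z_1,\dots)$ of vectors in $W$, where $Z_0=c$ and the rest are unknown. Take further unknowns $T_1,\dots,T_{J+1}\in W$. Put
\[
(p_j,p_j')=(P_j(Z),P_j'(Z))\quad(1\le j\le J),\qquad (p_{J+1},p_{J+1}')=(b,T_1),
\]
and set $n_{J+1}=1$. For $1\le j\le J+1$, define
\[
(u_{2j-1},v_{2j-1})=(T_j,\,p_j'),\qquad (u_{2j},v_{2j})=(-p_j-p_j',\,T_j).
\]
Finally, let
\[
(u_0,v_0)=\sum_{j=1}^{J+1}n_j\,(u_{2j-1}+u_{2j},\,v_{2j-1}+v_{2j}).
\]
With $\epsilon_0=-1$ and $\epsilon_i=1$ for $i\ge1$, consider the equation
\begin{equation}\label{matrix}
\sum_i\epsilon_i\bigl(\lambda\,u_i\otimes u_i+(\lambda+1)\,v_i\otimes v_i+u_i\otimes v_i-v_i\otimes u_i\bigr)=0 .
\end{equation}

Let $\lambda$ be an integer with $|\lambda|\ge D$. Put $\mu=1+1/\lambda>0$, $\theta=\sqrt{-\mu}$, and $z_i=u_i+\theta v_i\in W\otimes\C$. Separating symmetric and antisymmetric parts shows that \eqref{matrix} is equivalent to
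\begin{equation}\label{hermitian}
\sum_{i\ge1}z_i\otimes z_i^*=z_0\otimes z_0^*,
\end{equation}
where $*$ denotes complex conjugation.

\smallskip
\emph{Step 2: a solution of \eqref{matrix} makes the system solvable.}
By \eqref{hermitian}, a complex linear form that kills $z_0$ kills every $z_i$. So all the $z_i$ lie in $\C z_0$. The vectors $u_i,v_i$ span $W\otimes\R$, since their span contains $p_1=c$ and $p_{J+1}=b$. Hence $z_0$ is not a complex multiple of a real vector. It follows that
\[
\C z_0=\{Kv+\theta v: v\in W\otimes\R\}
\]
for a real linear map $K$. As this line is stable under multiplication by $\theta$, we have $K^2=-\mu$.

Thus $u_i=Kv_i$ for all $i$. This says that $T_j=Kp_j'$ and $-p_j-p_j'=KT_j=-\mu p_j'$, and so
\[
p_j'=\lambda p_j\qquad(1\le j\le J+1).
\]
Taking $j=1$ and $j=J+1$ gives $\lambda Kc=T_1=\lambda b$. Therefore
\begin{equation}\label{K}
Kc=b,\qquad Kb=-\mu c .
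\end{equation}

Let $X$ and $Y$ be the tuples of $c$-coordinates and $b$-coordinates of $Z$. They are $\lambda$-geometric, with $X_0=1$ and $Y_0=0$. In particular, $P_0(Y)=0$ by (ii). Define $\zeta(\beta b+\gamma c)=\gamma+\theta\beta$. By \eqref{K}, we have $\zeta(Kv)=\theta\zeta(v)$ and $Kv+\theta v=\zeta(v)(b+\theta c)$. So \eqref{hermitian} becomes $\sum\epsilon_i|\zeta(v_i)|^2=0$. Now
\begin{gather*}
\zeta(v_{2j-1})=\lambda\zeta(p_j),\qquad \zeta(v_{2j})=\lambda\theta\zeta(p_j),\\
\zeta(v_0)=\lambda(1+\theta)\bigl(P_0(X)+\theta\bigr).
\end{gather*}
Here $\zeta(p_j)=P_j(X)+\theta P_j(Y)$ for $j\le J$, and $\zeta(p_{J+1})=\theta$. Consequently
\begin{equation}\label{norm}
\sum_i\epsilon_i|\zeta(v_i)|^2=\lambda^2(1+\mu)\bigl(\Psi(X)+\mu\Psi(Y)\bigr).
\end{equation}
By (iv), the quadratic system is solvable.

\smallskip
\emph{Step 3: the converse.}
Suppose that the system is solvable. Let $\lambda$ be a large odd multiple of $D$, and take $X$ from (iii). Set
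\[
Z=Xc,\qquad T_j=\lambda P_j(X)\,b\quad(j\le J),\qquad T_{J+1}=-(\lambda+1)c .
\]
With $K$ defined by \eqref{K}, we have $p_j'=\lambda p_j$ and $u_i=Kv_i$ for all $i,j$. The calculation \eqref{norm}, with $Y=0$, shows that \eqref{matrix} holds.

We also need to know that, for this solution, the matrix
\[
\Gamma=\sum_i\epsilon_i(u_i\otimes u_i+v_i\otimes v_i)
\]
is invertible modulo $3$. Modulo $3$ we have $\lambda\equiv0$, and $P_0(X)\equiv1$ by (ii). The two pairs belonging to $j\le J$ reduce to $(0,0)$ and $(-P_j(X)c,0)$, and $\sum_{j=1}^JP_j(X)^2=P_0(X)^2\equiv1$. The two pairs belonging to $J+1$ reduce to $(-c,0)$ and $(-b,-c)$. Lastly, $(u_0,v_0)\equiv(-b-2c,-c)$. Therefore
\[
\Gamma\equiv b\otimes b+2\,c\otimes c-(b+2c)\otimes(b+2c)
=\begin{pmatrix}0&-2\\-2&-2\end{pmatrix},
\]
which is invertible modulo $3$.

\smallskip
\emph{Step 4: the equations in $G$.}
List the finitely many residue classes modulo $3$ of the unknown vectors for which $\Gamma$ is invertible modulo $3$. For each class we build one equation. Represent each unknown vector by a word $w_0w^3$, where $w_0\in\langle b,c\rangle$ is a constant with the prescribed residue and $w$ is a new group variable. Each $u_i$ and $v_i$ is an integer combination of the unknown vectors and of $b,c$. Represent them by the corresponding words $U_i$ and $V_i$. Let $y=a^Dt^{2D}$, with $t$ one more variable. The equation is
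\begin{equation}\label{group}
\prod_i\Bigl([y,U_i,U_i]\,[ya,V_i,V_i]\,[a,U_i,V_i]\,[a,V_i,U_i]^{-1}\Bigr)^{\epsilon_i}=1 .
\end{equation}

Suppose that it has a solution, and put $u_i=\bar U_i$ and $v_i=\bar V_i$. The component of degree zero in $a$ gives
\[
\sum_i\epsilon_i\bigl(\det(\bar y,u_i)\,u_i+\det(\bar y,v_i)\,v_i\bigr)=0 .
\]
This says that $\Gamma$ annihilates the linear form $\det(\bar y,\cdot)$. Since $\det\Gamma\neq0$, we get $\bar y=0$. So $y\in a^\lambda G_2$ for an odd multiple $\lambda$ of $D$. The component of degree one is now exactly \eqref{matrix}, and Step 2 shows that the quadratic system is solvable.

Conversely, if the system is solvable, the solution from Step 3 lies in one of the listed classes. Realize it by giving the variables $w$ values in $\langle b,c\rangle$, and by taking $t$ to be the power of $a$ for which $y=a^\lambda$. The left side of \eqref{group} is then homogeneous of degree one in $a$, and it vanishes by \eqref{matrix}.

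The quadratic system is thus solvable if and only if one of finitely many computable equations over $G$ is solvable. Now apply (C).
\end{proof}

\begin{proposition}\label{N42}
$\EP_1$ is undecidable in $N(p,2)$ for all $p\ge4$.
\end{proposition}

\begin{proof}
Let $a,b$ be the generators. We use variables $x_1,x_2,\dots$ and the constant $x_0=b$. Write $n_i$ for the exponent sum of $b$ in $x_i$, so that $n_0=1$.

First let $G=N(4,2)$. Take integer polynomials $Q$ and $C$ in $n_1,n_2,\dots$, of degrees at most two and three. Choose integers $\gamma_{ij}$ and $\delta_{ijk}$ such that, when $n_0=1$,
\[
Q=\sum\gamma_{ij}n_in_j,\qquad C=\sum\gamma_{ij}n_in_j(n_i+n_j-2)+\sum\delta_{ijk}n_in_jn_k .
\]
Consider the word
\[
w=\prod[a,x_i,x_j]^{2\gamma_{ij}}\prod[a,x_i,x_j,x_k]^{\delta_{ijk}} .
\]
Let $A=\Z[\tau]/(\tau^4)$, and let $b$ act on $A$ as multiplication by $1+\tau$. The group $A\rtimes\langle b\rangle$ is four-step nilpotent, so there is a homomorphism $\phi$ from $G$ to it with $\phi(a)=1\in A$ and $\phi(b)=b$. On $A$, taking the commutator with $\phi(x_i)$ is multiplication by $(1+\tau)^{n_i}-1$. Expanding gives
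\[
\phi(w)=2Q(n)\,\tau^2+C(n)\,\tau^3 .
\]
So a solution of $w=1$ gives a common zero of $Q$ and $C$.

Conversely, given a common zero, put $x_i=b^{n_i}$. The group $G_2$ is abelian, because $G_2/G_3$ is cyclic and $[G_2,G_3]=1$. Its subgroup generated by $[a,b]$, $[a,b,b]$ and $[a,b,b,b]$ is normalized by $b$, and contains every $[a,b^n]$. Hence $w$ lies in the subgroup generated by $[a,b,b]$ and $[a,b,b,b]$. These generators map to $\tau^2$ and $\tau^3$, so $\phi$ is injective on that subgroup, and $w=1$. Proposition~\ref{few}(b) now gives the result for $p=4$.

For $p\ge5$, we include the known argument. Given a quadratic system, write $\sum_s Q_s(n)^2=\sum\gamma_{ijkl}n_in_jn_kn_l$. Let $R=[a,b,\dots,b]$ have $p-4$ entries, so that $R=a$ if $p=5$. The component of
\[
\prod[R,x_i,x_j,x_k,x_l]^{\gamma_{ijkl}}\in G_p
\]
of degree one in $a$ is $[R,b,b,b,b]$ raised to the power $\sum_sQ_s(n)^2$. When $x_i=b^{n_i}$, there are no other components. So this word takes the value $1$ exactly when the system is solvable.
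\end{proof}

Propositions~\ref{N33} and~\ref{N42}, together with the retractions between groups of different ranks, prove our second main result.

\begin{theorem}\label{undecidable}
$\EP_1$ is undecidable in $N(p,q)$ for all $p\ge3$ and $q\ge2$ with $(p,q)\neq(3,2)$.
\end{theorem}

\begin{remark}
The group $N(3,2)$ remains open. With $x_0=b$ and $n_i$ as in the last proof, consider the equation
\[
[a,y]\prod[a,x_i,x_j]^{\gamma_{ij}}\prod[y,x_i,x_j]^{\delta_{ij}}=1
\]
in this group. Modulo $G_3$, it forces $y\in a^sG_2$ for some integer $s$. The exponent of $[a,b,b]$ is then $Q(n)+sQ'(n)$, where $Q=\sum\gamma_{ij}n_in_j$ and $Q'=\sum\delta_{ij}n_in_j$. Conversely, a zero of this polynomial gives the solution $y=a^s$, $x_i=b^{n_i}$.

An algorithm for $N(3,2)$ would therefore decide every cubic equation $Q+sQ'=0$, where $Q$ and $Q'$ are arbitrary quadratic polynomials in variables other than $s$. We know of no such algorithm, even for the equations $f(x)+g(y)+kxyz=0$ with $f$ and $g$ quadratic. See \cite{grechuk} for individual equations of this kind.
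\end{remark}

\end{document}
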